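\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float,algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{lowerformal}{Theorem~\ref{thm:lower}}
\newtheorem*{upperformal}{Theorem~\ref{thm:upper}}

\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\leaf}{leaf}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\Lap}{Lap}

\title{An Exponential Separation Between Oblivious and Adaptive\\
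Private Counting Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bun, Steinke, and Ullman [SODA 2017] asked whether counting queries are harder
to answer under differential privacy when they are chosen \emph{adaptively}
than when they arrive online from an \emph{oblivious} analyst. Nikolov and Tang
recently showed that the optimal errors in the two models agree up to
poly-logarithmic factors once the dataset is sufficiently large. We show that
in general the two models are exponentially far apart. We construct a class of
counting queries for which a dataset of $n$ records suffices to answer
$2^{\Omega(n^{1/3})}$ oblivious online queries to within $1/100$, while no
private mechanism answers $O(n^9\log^4 n)$ adaptive queries to within $1/3$.
The queries are Boolean, the class has VC dimension at most six, and the lower
bound is unconditional.

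Our analyst forces any accurate mechanism to reveal many nodes of a private
random tree. The main new ingredient is a recursive secret sharing
construction, which hides from the mechanism what each query is testing while
keeping the VC dimension constant.
\end{abstract}

\section{Introduction}
Differential privacy~\cite{DMNS06} limits how much a single record can affect
the outcome of a data analysis. Throughout, a dataset is a tuple
$X=(x_1,\ldots,x_n)$ of records from a countable universe $\U$. Its size $n$ is
public, and two datasets are \emph{neighbors} if they differ in at most one
position.

\begin{definition}[Differential privacy~\cite{DMNS06}]
A mechanism $\M$ is $(\eps,\delta)$-differentially private, or
$(\eps,\delta)$-DP, if
$\Pr[\M(X)\in \mathcal E]\le e^{\eps}\Pr[\M(X')\in\mathcal E]+\delta$ holds for
all neighbors $X,X'$ and all events $\mathcal E$.
\end{definition}

An analyst can put questions to a private mechanism in three ways.
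\emph{Offline} queries are submitted in one batch. \emph{Oblivious} online
queries are fixed in advance, but each must be answered before the next is
shown. \emph{Adaptive} queries may also depend on the earlier answers. The last
model is the one needed for exploratory analysis, and for algorithms that call
a private mechanism as a subroutine. This paper is about how much it costs.

\subsection*{Counting Queries}
\begin{definition}[Counting Query]
A counting query is a predicate $q:\U\to\{0,1\}$. Its answer on $X\in\U^n$ is
the fraction $q(X)=\frac1n\sum_{i=1}^n q(x_i)$. We say that $q$
\emph{accepts} $x$ if $q(x)=1$.
\end{definition}

When all predicates are allowed, the three models are essentially equivalent.
Private multiplicative weights~\cite{HR10} answers $m$ adaptive queries to
constant accuracy from about $\sqrt{\log N}\log m$ records, where $N=|\U|$, and
this is nearly optimal even offline~\cite{BUV14}. The picture changes when the
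queries come from a structured class $\Q$, which a mechanism can exploit.
Bun, Steinke, and Ullman~\cite{BSU17} found a class of counting queries for
which exponentially more queries can be answered offline than online. They also
separated oblivious from adaptive analysts, but only for \emph{search queries},
whose answers are vectors subject to a specially designed notion of accuracy.
They left it open whether the two online models can be separated for counting
queries (which they call statistical queries), or are equivalent.

Later results pointed towards equivalence. Nikolov, Tang, and
Ullman~\cite{NTU26} gave a mechanism for oblivious linear queries whose error is
competitive with the best offline factorization mechanism. Nikolov and
Tang~\cite{NT26} obtained such a guarantee for adaptive queries. They concluded
that, on sufficiently large datasets, the optimal errors in all three models
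agree up to factors poly-logarithmic in $N$ and $m$. This leaves the regime in
which the question was posed: constant accuracy, and no bound on the size of
the universe.

\subsection*{Our Results}
We answer the question of Bun, Steinke, and Ullman with an exponential
separation. Interactive privacy and accuracy are defined in
Section~\ref{sec:prelims}.

\begin{theorem}[Separation]\label{thm:sep}
There is a class $\Q$ of counting queries such that the following hold for all
sufficiently large dataset sizes $n$.
\begin{enumerate}
\item For some $m=2^{\Omega(n^{1/3})}$, a $(1,1/m)$-DP mechanism answers any
$m$ oblivious online queries from $\Q$ to within $1/100$, with probability at
least $99/100$.
\item For some $m=O(n^9\log^4 n)$, no $(1,\frac1{20n})$-DP mechanism answers
$m$ adaptive queries from $\Q$ to within $1/3$ with probability at least $1/2$.
\end{enumerate}
With the number of queries and the privacy parameters of item 2, oblivious
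queries can be answered to within $\tilde O(n^{-1/5})$.
\end{theorem}

Thus adaptivity raises the sample complexity of $m$ queries from $O(\log^3m)$
to $\tilde\Omega(m^{1/9})$. The mechanism in item~1 remains private against
adaptive analysts, so it is only accuracy that adaptivity destroys. The theorem
combines two statements, the first of which is our main contribution.

\begin{theorem}[Main Lower Bound, Informal, Full Version in
Section~\ref{sec:lower}]\label{thm:lower}
There are classes of counting queries of VC dimension at most $6$ for which
privately answering $m$ adaptive queries to constant accuracy requires
$\tilde\Omega(m^{1/9})$ records.
\end{theorem}

In the hard instance, the $n$ records hold nested random subtrees of a deep
binary tree. Each query carries a hidden threshold on the leaves, and a record
can compare this threshold only with the leaves of its own subtree. As the
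threshold moves from the far left to the far right, an accurate answer has to
rise from about $0$ to about $1$. The expected answer cannot change while the
threshold crosses a node that no record holds. The analyst therefore looks for
a node across which the answer does rise, marks it, and continues with the
node's two children. After $\tilde O(k^3)$ queries it has marked $k$ nodes, all
held by the dataset. A fingerprinting argument shows that no private algorithm
can do this once $k$ exceeds about $n^3$. Adaptivity is what lets the analyst
follow the mechanism down the tree.

The difficulty is to hide the thresholds without making the class hard for
oblivious analysts as well. We could give each record a one-time pad for each
of its leaves, fresh for every query. Then the class would contain the one-way
marginals, which are hard even offline~\cite{BUV14}. As with the prefix queries
of~\cite{BSU17}, we could repair this by having each query list the earlier
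pads and reject the records that disagree with them. But then a query can
reject an arbitrary subset of a large set of records, so the VC dimension is
large and the class is again hard offline.

We replace the pads by secret shares, which we build in $n$ rounds. In round
$i+1$, the subtree of record $i+1$ is shared among \emph{all possible values}
of record $i$. As a result, the other records say no more about a record's
subtree than their own subtrees do, which is what the fingerprinting argument
needs. At the same time, no three records have the property that each can be
inconsistent with a sharing that fits the other two. Any such triple would
descend to a triple of the same kind in the previous round. This fact bounds
the VC dimension.

\begin{theorem}[Upper Bound, Informal, Full Version in
Section~\ref{sec:upper}]\label{thm:upper}
For a class of constant VC dimension, $O(\log^2 m\cdot\log(m/\delta))$ records
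suffice to answer $m$ oblivious online queries to constant accuracy with
$(1,\delta)$-DP.
\end{theorem}

This half adapts the shrinkage technique that Yan~\cite{Yan26} introduced for
private prediction: whenever a query is ambiguous, keep a random side of the
version space. We apply it to a version space of small synthetic datasets, in
the style of~\cite{BLR08}.

We do not claim that the exponent $1/9$ is optimal. Our oblivious mechanism is
not computationally efficient, and the part of the universe used against
datasets of size $n$ is as large as an exponential tower of height $O(n)$. This
is consistent with~\cite{NT26}, whose bounds grow with $\log N$. Some such
growth is unavoidable: by~\cite{HR10}, item~2 of Theorem~\ref{thm:sep} requires
$\log N\ge n^{2-o(1)}$.

\subsection*{Related Works}
For thresholds on the real line, $O(\log m)$ records suffice even against
adaptive analysts~\cite{BSU17}, and Cohen et al.~\cite{CLNSS24} proved a
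logarithmic lower bound for online thresholds. Bun, Gaboardi, and
Wagaman~\cite{BGW26} separate oblivious from adaptive \emph{data streams} under
continual observation, using a variant of the search problem of~\cite{BSU17}.
Yan~\cite{Yan26} asks whether private prediction against adaptive adversaries
has poly-logarithmic sample complexity for every VC class. Accuracy there is
measured on average over a distribution, and our lower bound does not address
that question.

Our analyst borrows from traitor tracing. Comparing the answers at adjacent
thresholds goes back to Boneh and Shaw~\cite{BS98}, and splitting an implicated
set in two to Fiat and Tassa~\cite{FT01}. Interactive tracing with queries that
can be read only on the sample is the basis of the lower bounds for adaptive
data analysis~\cite{HU14,SU15}. Here the objects traced are nodes that many
records share, so finding one does not by itself violate privacy. Our second
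step, which does yield a violation, is in the spirit of the fingerprinting
lower bounds for marginals and for top-$k$ selection~\cite{BUV14,BU17,SU17}.

The structure built in Section~\ref{sec:flags} was modeled on the free
pseudospaces of model theory~\cite{Tent14,BMZ14}, although we use no results
about them. For the different problem of private PAC learning, Stemmer and
Tsfadia~\cite{ST26} recently gave classes of VC dimension two whose sample
complexity is superlinear in their Littlestone dimension.

\section{Preliminaries}\label{sec:prelims}
\subsection{Notational Conventions}
\begin{itemize}
\item We write $[a]=\{1,\ldots,a\}$, and $\one\{\cdot\}$ for an indicator.
\item The dataset size is $n$, and the number of queries is $m$.
\item Two partial functions are \emph{compatible} if they agree wherever both
are defined.
\end{itemize}

\subsection{VC Dimension}
A class $\Q$ \emph{shatters} a finite set of records if every subset of it is
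the set of its members accepted by some query. The \emph{VC dimension} is the
largest size of a shattered set. The \emph{dual VC dimension} is defined by
exchanging the roles of records and queries. We use three classical facts.

\begin{lemma}\label{lem:vcfacts}
Let $\Q$ have VC dimension at most $d\ge1$ and dual VC dimension $d^*$.
\begin{enumerate}
\item \textup{\cite{Assouad83}} We have $d^*<2^{d+1}$.
\item \textup{\cite{Sauer72}} For any $q_1,\ldots,q_m\in\Q$, the vector
$(q_1(x),\ldots,q_m(x))$ takes at most $(m+1)^{d^*}$ values as $x$ ranges
over $\U$.
\item \textup{\cite{LLS01}} There is an absolute constant $C_0$ such that, for
every dataset $X$, every $\alpha\in(0,1)$ and every integer
$r\ge C_0d/\alpha^2$, some $H\in\U^r$ has $|q(H)-q(X)|\le\alpha/2$ for all
$q\in\Q$.
\end{enumerate}
\end{lemma}

\subsection{Basic Tools for Differential Privacy}
Privacy is preserved by post-processing, and the adaptive composition of $c$
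algorithms that are each $(\eps_0,0)$-DP is $(c\eps_0,0)$-DP~\cite{DR14}. A
real function of the dataset has \emph{sensitivity} $s$ if its values on
neighbors differ by at most $s$.

\begin{lemma}[AboveThreshold, {\cite[Theorem 3.23]{DR14}}]\label{lem:at}
Fix a real number $t$ and draw $\nu_0\sim\Lap(2/\eps_0)$. For each function $f$
in an adaptively chosen sequence of functions of sensitivity $1$, draw a fresh
$\nu\sim\Lap(4/\eps_0)$ and report whether $f(X)+\nu\ge t+\nu_0$. Stop after
the first positive report. This procedure is $(\eps_0,0)$-DP.
\end{lemma}

\subsection{Interactive Differential Privacy}
An interactive mechanism $\M$ knows the class $\Q$ and holds $X\in\U^n$. An
analyst $A$ submits at most $m$ queries $q_t\in\Q$, and receives an answer
$o_t$ to each before submitting the next. An \emph{oblivious} analyst fixes all
the queries beforehand, while an \emph{adaptive} one may use the earlier
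answers. The \emph{transcript} is the sequence of queries and answers.

\begin{definition}[Privacy and Accuracy of Interactive Algorithms]
Against a given type of analyst, $\M$ is $(\eps,\delta)$-DP if, for every
analyst of that type, the map from $X$ to the transcript is $(\eps,\delta)$-DP.
It is $(\alpha,\beta)$-accurate for $m$ queries if, for every analyst of that
type and every $X\in\U^n$, we have $\max_t|o_t-q_t(X)|\le\alpha$ with
probability at least $1-\beta$.
\end{definition}

\section{Encoding Chains of Sets by Secret Sharing}\label{sec:flags}
This section builds the combinatorial object behind our query class. We start
with a form of additive secret sharing in which a party holds no share of the
coordinates that it knows.

\begin{definition}[Sharing Scheme]
Let $P$ be a finite set of \emph{parties} and $E$ a finite set of
\emph{coordinates}. Each $p\in P$ has a \emph{known set} $K(p)\subseteq E$. Let
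$*$ be a symbol outside $P$. The \emph{slots} are the pairs $(p,e)$ with
$p\in P$ and $e\in E\setminus K(p)$, together with the pairs $(*,e)$ for
$e\in E$.

A \emph{sharing} is a function $g$ from the slots to $\F_2$. Its \emph{value}
is the vector $\val(g)\in\F_2^E$ whose entry $e$ is the sum of $g$ over the
slots with second component $e$. For $U\subseteq P$, a \emph{$U$-view} is an
$\F_2$-valued function on the slots whose first component is not in $U$. We
write $g^{-U}$ for the $U$-view obtained by restricting $g$.
\end{definition}

The slots $(*,e)$ ensure that every vector in $\F_2^E$ is the value of some
sharing.

\begin{lemma}\label{lem:share}
Every sharing scheme has the following properties.
\begin{enumerate}
\item[(a)] If $e\in K(p)$ for all $p\in U$, then $\val(g)_e$ is determined by
the view $v=g^{-U}$. We denote it by $\val(v)_e$.
\item[(b)] Let $s,s'\in\F_2^E$ agree on $K(p)$, and let $g,g'$ be uniformly
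random sharings with values $s,s'$. Then $g^{-\{p\}}$ and $(g')^{-\{p\}}$ have
the same distribution.
\item[(c)] Let $j\ge1$, and let $v_i$ be a $U_i$-view for $0\le i\le j$, with
$v_0$ compatible with each of the others. If some sharing extends
$v_1,\ldots,v_j$ but not $v_0$, then
$(U_1\cap\cdots\cap U_j)\setminus U_0\neq\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), every slot with second component $e$ lies in the domain of the view.

For (b), add $s_e+s'_e$ to the slot $(p,e)$ for each $e\notin K(p)$. This is a
bijection from the sharings with value $s$ to those with value $s'$, and it
preserves the $\{p\}$-view.

For (c), let $g$ be such a sharing. It disagrees with $v_0$ at a slot $(p,e)$
with $p\notin U_0$. If $p\notin U_i$ for some $i\ge1$, then $v_i$ is defined at
this slot, and agrees there with both $g$ and $v_0$. This is impossible, so
$p\in U_i$ for all $i\ge 1$.
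\end{proof}

Say that three sets $U_1,U_2,U_3$ form a \emph{triangle} if, for each
$j\in[3]$, some element lies outside $U_j$ and inside the other two sets.

\begin{proposition}\label{prop:flags}
For every finite set $E$ and every $n\ge0$ there are finite sets
$P\subseteq Z$, maps $T:Z\to2^E$ and $\up:Z\to2^P$, and a randomized
\emph{encoding} of each chain $T_1\subseteq\cdots\subseteq T_n\subseteq E$ by a
tuple $(z_1,\ldots,z_n)\in Z^n$, with the following properties.
\begin{enumerate}
\item[(F1)] If $p\in\up(z)$ then $T(z)\subseteq T(p)$.
\item[(F2)] In every encoding, $T(z_i)=T_i$ and $z_n\in\up(z_i)$ for all
$i\in[n]$.
\item[(F3)] If two chains differ only in position $i$, then their encodings
give the same distribution to $(z_j)_{j\ne i}$.
\item[(F4)] No three of the sets $\up(z)$, $z\in Z$, form a triangle.
\end{enumerate}
\end{proposition}

The plain encoding $z_i=T_i$, with $\up(z)$ the family of supersets of $z$,
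satisfies everything except (F4).

\begin{proof}
We use induction on $n$. For $n=0$ take $Z=P=\emptyset$. Given the objects for
$n$, consider the sharing scheme with parties $P$, coordinates $E$, and known
sets $K(p)=T(p)$. Let $P'$ be the set of all its sharings, and let $Z'$ be the
disjoint union of $P'$ and
\[
\{(z,v): z\in Z,\ v\text{ is an $\up(z)$-view, and }\val(v)_e=1
\text{ for all }e\in T(z)\}.
\]
The last condition makes sense by (F1) and Lemma~\ref{lem:share}(a). Define
\begin{align*}
T'(g)&=\{e:\val(g)_e=1\}, & \up'(g)&=\{g\},\\
T'(z,v)&=T(z), & \up'(z,v)&=\{g\in P': g\text{ extends }v\}.
\end{align*}
To encode $T_1\subseteq\cdots\subseteq T_{n+1}$, first encode
$T_1,\ldots,T_n$ as $(z_1,\ldots,z_n)$. Independently, draw a uniformly random
sharing $g$ whose value is the indicator vector of $T_{n+1}$. Output
\[
z'_i=\bigl(z_i,\ g^{-\up(z_i)}\bigr)\quad\text{for }i\in[n],
\qquad z'_{n+1}=g.
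\]
These elements lie in $Z'$ because $T(z_i)=T_i\subseteq T_{n+1}$. Properties
(F1) and (F2) follow directly from the definitions.

For (F3), suppose first that the two chains differ in a position $i\le n$. The
tuple $(z'_j)_{j\ne i}$ is a function of $(z_j)_{j\in[n]\setminus\{i\}}$ and
$g$. These two are independent, and each has the same distribution for both
chains, the first by induction. Now suppose $i=n+1$, where we may assume
$n\ge1$. The tuple $(z_1,\ldots,z_n)$ has the same distribution for both
chains, so condition on it. Since $z_n\in\up(z_j)$ for all $j\in[n]$, the tuple
$(z'_1,\ldots,z'_n)$ is a function of $g^{-\{z_n\}}$. The two choices of
$T_{n+1}$ both contain $T_n=K(z_n)$, so their indicator vectors agree on
$K(z_n)$. Lemma~\ref{lem:share}(b) now gives (F3).

For (F4), associate with each element of $Z'$ a set $U\subseteq P$ and a
$U$-view. For $(z,v)$ these are $\up(z)$ and $v$, and for $g\in P'$ they are
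$\emptyset$ and $g$. In both cases $\up'$ is the set of sharings that extend
the view. Suppose that the sets $\up'$ of three elements form a triangle, and
let $U_1,U_2,U_3$ be the associated sets. Any two of the three views have a
common extension, so they are compatible. Applying Lemma~\ref{lem:share}(c)
three times shows that $U_1,U_2,U_3$ form a triangle. In particular none of
them is empty, so all three are of the form $\up(z)$ with $z\in Z$. This
contradicts (F4) for $n$.
\end{proof}

\section{Lower Bound for Adaptive Private Query Release}\label{sec:lower}
We first define the query class and bound its VC dimension. We then show that
an adaptive analyst can use any accurate mechanism to find many nodes of
positive weight in a random tree. Finally, we show that privacy rules this out.

Fix $n\ge2$ and a sufficiently large absolute constant $C$, and set
\begin{equation}\label{eq:params}
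\begin{aligned}
\lambda&=\sqrt{2\ln(120n)}, & k&=\lceil33\lambda^2n^3\rceil, &
L&=\lceil Ck^2\ln k\rceil,\\
\Gamma&=\sqrt{5L\ln(40k)}, & R&=L(2^k+1), & m&=2L(k+2).
\end{aligned}
\end{equation}
Note that $m=O(n^9\log^4n)$.

\subsection{The Query Class}
Take the complete binary tree of depth $k$, with its leaves numbered
$1,\ldots,2^k$ from left to right. Let $E$ be its set of non-root nodes. For
$T\subseteq E$, let $J(T)$ be the set of leaves that belong to $T$ together
with all their non-root ancestors. For $y\in\{0,\ldots,2^k\}$, the
\emph{threshold vector} $\theta_y$ has entries
$\theta_y(\ell)=\one\{\ell\le y\}$, indexed by the leaves.

Apply Proposition~\ref{prop:flags} to $E$ and $n$, and write $J(z)=J(T(z))$.
For the rest of this section, sharings and views refer to one more sharing
scheme. Its parties are $P$, its coordinates are the leaves, and its known sets
are $K(p)=J(p)$.

\begin{definition}[The Class $\Q_n$]
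A record in the universe $\U_n$ is a tuple $x=(z,v_1,\ldots,v_R)$, where
$z\in Z$ has $J(z)\ne\emptyset$ and each $v_\tau$ is an $\up(z)$-view. Set
\[
\leaf(x)=\min J(z),\qquad \bit_\tau(x)=\val(v_\tau)_{\leaf(x)}\in\{0,1\}.
\]
For every \emph{time} $\tau\in[R]$ and all sharings $g_1,\ldots,g_{\tau-1}$
whose values are threshold vectors, $\Q_n$ contains the query
$q[g_1,\ldots,g_{\tau-1}]$. It accepts $x$ if and only if
\[
g_\sigma\text{ extends }v_\sigma\text{ for all }\sigma<\tau,
\qquad\text{and}\qquad \bit_\tau(x)=1.
\]
\end{definition}

The bits are well defined by Lemma~\ref{lem:share}(a), since (F1) gives
$J(z)\subseteq J(p)$ for all $p\in\up(z)$. Both $\U_n$ and $\Q_n$ are finite.

\begin{lemma}\label{lem:vc}
The VC dimension of $\Q_n$ is at most $6$.
\end{lemma}
\begin{proof}
Call a time $\sigma$ \emph{regular} for two records $x,x'$ if their
$\sigma$-th views are compatible, and some threshold vector $\theta$ satisfies
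$\bit_\sigma(x)=\theta(\leaf(x))$ and $\bit_\sigma(x')=\theta(\leaf(x'))$. If a
query with time $\tau$ accepts both records, then every $\sigma<\tau$ is
regular for them, with $\theta=\val(g_\sigma)$.

Suppose that $x^1,\ldots,x^7$ are shattered, and let $z^1,\ldots,z^7$ be their
first components. Let $\tau^*$ be the first time that is not regular for some
pair of these records, and renumber so that this pair is $x^6,x^7$. If there is
no such time, set $\tau^*=R+1$. For each $j\in[5]$, choose a query that rejects
$x^j$ and accepts the other six records, and let $\tau_j$ be its time. This
query accepts $x^6$ and $x^7$, so $\tau_j\le\tau^*$. Hence each $j\in[5]$ falls
into one of three cases.
\begin{itemize}
\item $\bit_{\tau_j}(x^j)=0$ and $\tau_j=\tau^*$. Then $x^j$ is the only one of
the seven records whose bit at time $\tau^*$ is $0$. This holds for at most one
$j$.
\item $\bit_{\tau_j}(x^j)=0$ and $\tau_j<\tau^*$. The other six bits at time
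$\tau_j$ equal $1$, and $\tau_j$ is regular for every pair. So
$\leaf(x^j)>\leaf(x^i)$ for all $i\ne j$. This too holds for at most one $j$.
\item For some $\sigma<\tau_j$, the sharing $g_\sigma$ of the query does not
extend the $\sigma$-th view of $x^j$. It extends the other six $\sigma$-th
views, and all seven are pairwise compatible because $\sigma<\tau^*$. By
Lemma~\ref{lem:share}(c), some party lies outside $\up(z^j)$ and inside
$\up(z^i)$ for all $i\ne j$. Three such indices $j$ would give a triangle, so
by (F4) there are at most two.
\end{itemize}
The cases cover at most four of the five indices, a contradiction.
\end{proof}

\subsection{The Hard Instance and the Adaptive Analyst}
We draw a dataset and an analyst together, as follows.
\begin{enumerate}
\item Independently for each internal node, draw $c$ uniformly from
$\{0,\ldots,2n\}$. Give its right child the \emph{weight} $c$, and its left
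child the weight $2n-c$. Write $w(u)$ for the weight of $u\in E$.
\item Let $T_i=\{u\in E:w(u)\ge n+1-i\}$ for $i\in[n]$. Encode the chain
$T_1\subseteq\cdots\subseteq T_n$ as $(z_1,\ldots,z_n)$.
\item Independently of the above, and independently for each $\tau\in[R]$, draw
$y_\tau$ uniformly from $\{0,\ldots,2^k\}$, and then a uniformly random sharing
$g_\tau$ with value $\theta_{y_\tau}$. Write $\mathbf g=(g_1,\ldots,g_R)$.
\item Let $X=(x_1,\ldots,x_n)$, where
$x_i=\bigl(z_i,\ g_1^{-\up(z_i)},\ldots,g_R^{-\up(z_i)}\bigr)$.
\end{enumerate}
Every internal node has a child of weight at least $n$. Hence $J(T_1)$ is
nonempty, and all the $x_i$ lie in $\U_n$. Write
$q_\tau=q[g_1,\ldots,g_{\tau-1}]$. Then
$q_\tau(x_i)=\one\{\leaf(x_i)\le y_\tau\}$, and in particular
\begin{equation}\label{eq:marking}
q_\tau(X)=0\ \text{ if }y_\tau=0,\qquad q_\tau(X)=1\ \text{ if }y_\tau=2^k.
\end{equation}

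The leaves under a node $u$ form an interval $\{\lo(u)+1,\ldots,\hi(u)\}$. We
call $\lo(u)$ and $\hi(u)$ the \emph{ends} of $u$. The analyst is
Algorithm~\ref{alg:analyst}. It is deterministic once $\mathbf g$ is fixed, and
it uses neither the weights nor the $z_i$.

\begin{algorithm}[H]
\caption{The analyst $A_{\mathbf g}$}\label{alg:analyst}
\begin{algorithmic}[1]
\Require Sharings $g_1,\ldots,g_R$ with values
$\theta_{y_1},\ldots,\theta_{y_R}$.
\State $S\gets\emptyset$. Make the two children of the root \emph{active},
each with score $0$.
\For{$\tau=1,\ldots,R$}
  \If{$y_\tau$ is an end of an active node}
    \State Ask $q_\tau$, and let $a$ be the answer clipped to $[0,1]$.
    \State Add $a\cdot(\one\{y_\tau=\hi(u)\}-\one\{y_\tau=\lo(u)\})$ to the
    score of each active node $u$.
    \If{an active node $u$ has score at least $\Gamma$}
      \State Add $u$ to $S$ and deactivate it. \Comment{$u$ is \emph{marked}}
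      \State If $|S|<k$, make the two children of $u$ active, each with
      score $0$.
    \EndIf
    \State If $|S|=k$, or $m$ queries have been asked, exit the loop.
  \EndIf
\EndFor
\State \Return $S$.
\end{algorithmic}
\end{algorithm}

While the analyst runs, the intervals of the active nodes partition the leaves.
So at most one score increases in each step, and at most one node is marked.
The $j$-th marked node has depth at most $j$, so the children in line~8 exist.
At most $2k$ nodes are ever active, and together they have at most $k+2$
distinct ends.

Let $\mathcal B$ be the event that every $y\in\{0,\ldots,2^k\}$ occurs between
$0.9L$ and $1.1L$ times among $y_1,\ldots,y_R$. Each count is binomial with
mean $L$. By the Chernoff bound and the choice of $C$,
\begin{equation}\label{eq:balanced}
\Pr[\mathcal B]\ge1-2(2^k+1)e^{-L/300}\ge\tfrac{19}{20}.
\end{equation}
The next two lemmas concern the interaction of $A_{\mathbf g}$ with $\M(X)$,
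for an arbitrary mechanism $\M$.

\begin{lemma}[Accurate answers force many marks]\label{lem:complete}
If $\mathcal B$ holds and every answer is within $1/3$ of the truth, then
$|S|=k$.
\end{lemma}
\begin{proof}
Suppose $|S|<k$. On $\mathcal B$ the analyst asks at most $1.1L(k+2)<m$
queries, so it runs through all $R$ steps. The values $0$ and $2^k$ are always
ends of active nodes, so it asks every $q_\tau$ with $y_\tau\in\{0,2^k\}$.

Consider the sum of the scores of all nodes that were ever active. A query with
$0<y_\tau<2^k$ adds $a$ to one score and subtracts it from another. A query
with $y_\tau=2^k$ adds $a$ to the sum, and one with $y_\tau=0$ subtracts $a$.
By~\eqref{eq:marking}, the final sum is at least
$\frac23(0.9L)-\frac13(1.1L)>L/5$. On the other hand, no score ever exceeds
$\Gamma+1$, so the sum is at most $2k(\Gamma+1)$. This is less than $L/5$ when
$C$ is large enough, a contradiction.
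\end{proof}

\begin{lemma}[Marked nodes have positive weight]\label{lem:sound}
The probability that $\mathcal B$ holds and $S$ contains a node of weight $0$
is at most $1/20$.
\end{lemma}
\begin{proof}
Condition on the weights, on $z_1,\ldots,z_n$, and on the coins of $\M$, so
that only $\mathbf g$ is random. Let $v_\tau=g_\tau^{-\{z_n\}}$, and let
$\mathcal F_\tau$ be the $\sigma$-algebra generated by $g_1,\ldots,g_\tau$ and
\emph{all} of $v_1,\ldots,v_R$. By (F2), the dataset $X$ is a function of
$v_1,\ldots,v_R$. Hence $\mathcal F_{\tau-1}$ determines the dataset, the
interaction before step $\tau$, and the query $q_\tau$. It therefore determines
the clipped answer $a_\tau\in[0,1]$ that $\M$ would give if $q_\tau$ were asked
next. (Set $a_\tau=0$ if the analyst has stopped.)

Let $u$ be a node of weight $0$. Then $u\notin T_n$, so no leaf under $u$ lies
in $J(T_n)=K(z_n)$. The vectors $\theta_{\lo(u)}$ and $\theta_{\hi(u)}$ thus
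agree on $K(z_n)$. By Lemma~\ref{lem:share}(b), the view $v_\tau$ has the same
distribution given $y_\tau=\lo(u)$ as given $y_\tau=\hi(u)$. Different times
are independent, so conditioning $y_\tau$ on $\mathcal F_{\tau-1}$ is the same
as conditioning it on $v_\tau$. Since $y_\tau$ is uniform, Bayes' rule gives
\begin{equation}\label{eq:sym}
\Pr[y_\tau=\lo(u)\mid\mathcal F_{\tau-1}]
=\Pr[y_\tau=\hi(u)\mid\mathcal F_{\tau-1}].
\end{equation}

Number the nodes in the order in which they become active, left child first,
and fix $j\in[2k]$. Suppose that, at the start of step $\tau$, the analyst is
running, and the $j$-th node $u$ is active and has weight $0$. In that case let
$\zeta_\tau=\one\{y_\tau=\hi(u)\}-\one\{y_\tau=\lo(u)\}$, and otherwise let
$\zeta_\tau=0$. Both the case and the node $u$ are determined by
$\mathcal F_{\tau-1}$. By~\eqref{eq:sym}, the variable
$\zeta_\tau\in\{-1,0,1\}$ is symmetric given $\mathcal F_{\tau-1}$, and it is
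$\mathcal F_\tau$-measurable. Put $\mu=\Gamma/(2.2L)$. As
$\cosh(\mu a_\tau)\le e^{\mu^2/2}$, iterated conditioning gives
\[
\mathbb E\exp\Bigl(\mu\sum_{\tau=1}^Ra_\tau\zeta_\tau
-\frac{\mu^2}2\sum_{\tau=1}^R\zeta_\tau^2\Bigr)\le1.
\]
If the $j$-th node has weight $0$ and is marked, then
$\sum_\tau a_\tau\zeta_\tau\ge\Gamma$. On $\mathcal B$ we have
$\sum_\tau\zeta_\tau^2\le2.2L$. By Markov's inequality, these two events occur
together with probability at most $\exp(-\Gamma^2/(4.4L))\le1/(40k)$. A union
bound over $j\in[2k]$ completes the proof.
\end{proof}

\subsection{Privacy Prevents Finding Many Nodes}
Almost all nodes have positive weight. Nevertheless, a private algorithm cannot
name $k$ of them without a mistake.

\begin{lemma}\label{lem:select}
Suppose $\M$ is $(1,\frac1{20n})$-DP against adaptive analysts. Then the
probability that $|S|=k$ and all nodes of $S$ have positive weight is less than
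$0.3$.
\end{lemma}
\begin{proof}
Let $W=2n$. For a side $b\in\{\mathrm{left},\mathrm{right}\}$, let $E_b$ be the
set of nodes that are children on that side. The weights of the nodes in $E_b$
are independent and uniform on $\{0,\ldots,W\}$, and they determine all the
other weights. For $s\in[W]$, put
\[
\xi_s(u)=\one\{w(u)=s\}-\one\{w(u)=s-1\}.
\]
Call a set $S'\subseteq E$ \emph{$(b,s)$-biased} if
\[
\sum_{u\in S'\cap E_b}\xi_s(u)
>\lambda\Bigl(\sum_{u\in S'\cap E_b}\xi_s(u)^2\Bigr)^{1/2}.
\]

\emph{A set of $k$ nodes of positive weight is biased for some $(b,s)$.} Let
$S$ be such a set, and choose $b$ so that $S_b=S\cap E_b$ has at least $k/2$
elements. If $w(u)\ge1$, then
\[
\sum_{s=1}^W(W+1-s)\,\xi_s(u)=(W+1-w(u))-(W-w(u))=1.
\]
Also $\sum_s\xi_s(u)^2\le2$. So if $S$ were $(b,s)$-biased for no $s$, the
Cauchy--Schwarz inequality would give
\[
|S_b|=\sum_{s=1}^W(W+1-s)\sum_{u\in S_b}\xi_s(u)
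\le W\lambda\sum_{s=1}^W\Bigl(\sum_{u\in S_b}\xi_s(u)^2\Bigr)^{1/2}
\le W\lambda\sqrt{2W|S_b|}.
\]
Then $k\le2|S_b|\le4\lambda^2W^3=32\lambda^2n^3$, contrary
to~\eqref{eq:params}.

\emph{Each bias is unlikely.} Fix $(b,s)$. Call two weight assignments
\emph{equivalent} if one arises from the other by switching the weights of some
nodes of $E_b$ between $s-1$ and $s$, and adjusting their siblings accordingly.
Equivalent assignments give chains $T_1,\ldots,T_n$ that differ in at most one
position $i$, which depends only on $s$:
\begin{itemize}
\item If $s\le n$, the siblings keep weights of at least $n$, and remain in
every $T_j$. The switched nodes can enter or leave only $T_i$ for $i=n+1-s$.
\item If $s>n$, the switched nodes remain in every $T_j$. Their siblings move
between the weights $2n-s$ and $2n-s+1$, and can enter or leave only $T_i$ for
$i=s-n$.
\end{itemize}
Let $X'$ be $X$ with $x_i$ replaced by a fixed record of $\U_n$, and let $S'$
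be the output of $A_{\mathbf g}$ when it interacts with $\M(X')$. The pair
$(\mathbf g,X')$ is a function of $\mathbf g$ and $(z_j)_{j\ne i}$. By (F3) and
the independence of $\mathbf g$, the distribution of $S'$ given $w$ depends
only on the equivalence class of $w$.

Condition on this class and on $S'$. The nodes $u\in E_b$ with
$\xi_s(u)\ne0$ are now fixed, and their values $\xi_s(u)$ are independent
uniform signs. By Hoeffding's inequality, $S'$ is $(b,s)$-biased with
probability at most $e^{-\lambda^2/2}=1/(120n)$.

Now condition instead on $w$, on $z_1,\ldots,z_n$, and on $\mathbf g$. This
fixes the analyst and the neighbors $X$ and $X'$. Whether the output of the
analyst is $(b,s)$-biased is then an event about the transcript. Applying
privacy and averaging, we get
\[
\Pr[S\text{ is }(b,s)\text{-biased}]\le\frac e{120n}+\frac1{20n}.
\]
There are $2W=4n$ pairs $(b,s)$, so the probability in the lemma is at most
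$e/30+1/5<0.3$.
\end{proof}

These lemmas together give the lower bound.

\begin{lowerformal}[Main Lower Bound, Formal]
For every $n\ge2$, the class $\Q_n$ of counting queries over the finite
universe $\U_n$ has VC dimension at most $6$. For $m=O(n^9\log^4n)$ as
in~\eqref{eq:params}, no mechanism on datasets of size $n$ is both
$(1,\frac1{20n})$-DP and $(\frac13,\frac12)$-accurate for $m$ queries from
$\Q_n$ against adaptive analysts.
\end{lowerformal}
\begin{proof}
The VC bound is Lemma~\ref{lem:vc}. Suppose that $\M$ is such a mechanism, and
run $A_{\mathbf g}$ against $\M(X)$. Accuracy holds for every fixed dataset and
analyst, so all answers are within $1/3$ with probability at least $1/2$.
By~\eqref{eq:balanced} and Lemmas~\ref{lem:complete} and~\ref{lem:sound}, the
set $S$ consists of $k$ nodes of positive weight with probability at least
$\frac12-\frac1{20}-\frac1{20}=0.4$. This contradicts Lemma~\ref{lem:select}.
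\end{proof}

Accuracy entered the proof only through~\eqref{eq:marking}. The lower bound
therefore holds even if the mechanism needs to be accurate only on queries that
accept all of its records or none of them.

\section{Oblivious Private Query Release}\label{sec:upper}
We now show that bounded VC dimension is enough against oblivious analysts. The
random halving step and its analysis follow Yan~\cite{Yan26}.

\subsection{Shrinking a Set of Synthetic Datasets}
Let $\Q$ have VC dimension at most $d\ge1$ and dual VC dimension at most
$d^*\ge1$. Given $m\ge2$, $\eps\in(0,1]$ and
$\alpha,\beta,\delta\in(0,\frac12]$, set
\[
r=\Bigl\lceil\frac{C_0d}{\alpha^2}\Bigr\rceil,\qquad
c=\Bigl\lceil4rd^*\log_2(m+1)+8\ln\frac2\beta\Bigr\rceil,\qquad
\eta=\frac{8c}\eps\ln\frac{8mr}{\min(\beta,\delta)}.
\]
For a nonempty set $V\subseteq\U^r$ of synthetic datasets, define
\[
f_X(V)=n\cdot\min_{H\in V}\max_{q\in\Q}|q(H)-q(X)|,
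\]
and let $f_X(\emptyset)=2n$. The differences take finitely many values, so the
minimum and maximum are attained. For fixed $V$, the function $f_X(V)$ has
sensitivity $1$.

The mechanism maintains a set $V$ that contains a good approximation to $X$. To
compare $q(X)$ with a number, it splits $V$ according to the same comparison
and reports the side with the better approximation. If one side is clearly
better, neighboring datasets give the same report. Otherwise the sides are
about equally good, and the mechanism commits to a random one.

\begin{algorithm}[H]
\caption{Oblivious Query Release}\label{alg:mech}
\begin{algorithmic}[1]
\Require Dataset $X\in\U^n$; parameters $r,c,\eta,\eps$.
\State $V\gets\U^r$. Draw $\nu_0\sim\Lap(2c/\eps)$.
\For{$t=1,\ldots,m$}
  \State Receive $q_t$.
  \For{$j=1,\ldots,r$}
    \State $V_1\gets\{H\in V:q_t(H)\ge j/r\}$;\quad
    $V_0\gets V\setminus V_1$;\quad $\Delta\gets f_X(V_0)-f_X(V_1)$.
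    \State Draw $\nu\sim\Lap(4c/\eps)$.
    \If{$-|\Delta|/2+\nu\ge-2\eta+\nu_0$} \Comment{a \emph{tie}}
      \State Draw $b_j\in\{0,1\}$ uniformly, and set $V\gets V_{b_j}$.
      \State If this is the $c$-th tie, \emph{abort}: answer $0$ to this and
      all later queries.
      \State Redraw $\nu_0\sim\Lap(2c/\eps)$.
    \Else
      \State $b_j\gets\one\{\Delta>0\}$.\label{line:sign}
    \EndIf
  \EndFor
  \State Release $o_t=j^*/r$, where $j^*$ is the largest $j$ with $b_j=1$, or
  $0$ if there is none.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{upperformal}[Upper Bound, Formal]
Algorithm~\ref{alg:mech} is $(\eps,\delta)$-DP against adaptive analysts. It is
$(\alpha,\beta)$-accurate for $m$ queries against oblivious analysts whenever
\[
n\ \ge\ \frac{12c\eta}\alpha
=O\!\left(\frac1{\alpha\eps}
\Bigl(\frac{dd^*\log m}{\alpha^2}+\log\frac1\beta\Bigr)^2
\log\frac{md}{\alpha\beta\delta}\right).
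\]
\end{upperformal}
\begin{proof}
There are at most $mr$ tests. Sample in advance $mr$ values of $\nu$ and $mr$
values of $\nu_0$ for them, and let $\mathcal G$ be the event that all of these
have absolute value at most $\eta/2$. Then
$\Pr[\neg\mathcal G]\le2mr\,e^{-\eta\eps/(8c)}=\min(\beta,\delta)/4$. On
$\mathcal G$, every tie has $|\Delta|\le6\eta$, and every other test has
$|\Delta|>2\eta>2$.

\emph{Privacy.} Fix an analyst and neighbors $X,X'$. Let $\M$ denote the
algorithm. Let $\M_X$ be the variant that, whatever its input, uses the fixed
dataset $X$ to compute $\Delta$ in line~\ref{line:sign}. This variant accesses
its input only through at most $c$ runs of AboveThreshold with $\eps_0=\eps/c$,
applied to the functions $-|\Delta|/2$ of sensitivity $1$. It is therefore
$(\eps,0)$-DP. Clearly $\M_X(X)=\M(X)$. Now run $\M_X(X')$ and $\M(X')$ with
the same randomness. On $\mathcal G$ their transcripts coincide, because
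$|\Delta|>2$ for $X'$ forces $\Delta$ to have the same sign for $X$. So for
every event $\mathcal E$ about the transcript,
\[
\Pr[\M(X)\in\mathcal E]\le e^\eps\Pr[\M_X(X')\in\mathcal E]
\le e^\eps\Pr[\M(X')\in\mathcal E]+e^\eps\delta/4,
\]
and $e^\eps\delta/4\le\delta$.

\emph{Accuracy before aborting.} Assume $\mathcal G$. Initially
$f_X(V)\le\alpha n/2$, by Lemma~\ref{lem:vcfacts}(3). In every test
$f_X(V)=\min(f_X(V_0),f_X(V_1))$, so a tie raises $f_X(V)$ by at most $6\eta$.
Hence $f_X(V)\le\alpha n/2+6c\eta\le\alpha n$ throughout, and $V$ is never
empty. The reported side $V_{b_j}$ is either the new $V$ or the side that
attains the minimum. In both cases it contains some $H$ with
$|q_t(H)-q_t(X)|\le\alpha$.

If $j^*\ge1$, then $b_{j^*}=1$ gives $q_t(X)\ge j^*/r-\alpha$. If $j^*<r$, then
$b_{j^*+1}=0$ gives $q_t(X)\le j^*/r+\alpha$, since $q_t(H)$ is a multiple of
$1/r$. The first bound is trivial when $j^*=0$, and the second when $j^*=r$.
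Thus $|o_t-q_t(X)|\le\alpha$.

\emph{Aborting is unlikely.} Here we use that $q_1,\ldots,q_m$ are fixed in
advance. Partition $\U^r$ into classes according to the vector
$(q_1(H),\ldots,q_m(H))$. By Lemma~\ref{lem:vcfacts}(2) there are at most
$(m+1)^{rd^*}\le2^{c/4}$ classes, and $V$, $V_0$ and $V_1$ are always unions of
classes. At each tie, call the side with fewer classes \emph{lighter}, taking
$V_0$ if the numbers are equal. The lighter side is chosen with probability
$1/2$, independently of the past. On $\mathcal G$ the set $V$ is never empty,
so the lighter side is chosen at most $c/4$ times. By Hoeffding's inequality,
the probability that $\mathcal G$ holds and there are $c$ ties is at most
$e^{-c/8}\le\beta/2$. The total failure probability is at most
$\beta/4+\beta/2<\beta$.
\end{proof}

\subsection{The Separation}
\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $\U$ be the disjoint union of the universes $\U_n$ for $n\ge2$. Let $\Q$ be
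the union of the classes $\Q_n$, with each query extended by $0$ outside its
own universe. Some query accepts all members of a shattered set, so such a set
lies within a single $\U_n$ and is shattered by $\Q_n$ together with the zero
function. The proof of Lemma~\ref{lem:vc} uses only queries that accept some
record. Hence $\Q$ has VC dimension at most $6$, and by
Lemma~\ref{lem:vcfacts}(1) its dual VC dimension is at most $127$.

Item~2 follows from Theorem~\ref{thm:lower}, since a mechanism for $\Q$ is in
particular a mechanism for $\Q_n$. For $\eps=1$ and $\beta=1/100$,
Theorem~\ref{thm:upper} needs
$n=O(\alpha^{-5}\log^2m\cdot\log\frac m{\alpha\delta})$ records. Taking
$\alpha=1/100$ and $\delta=1/m$ gives item~1. Taking $m$ as
in~\eqref{eq:params} and $\delta=\frac1{20n}$ allows
$\alpha=O(n^{-1/5}\log^{3/5}n)$, which is the last claim.
\end{proof}

\end{document}
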